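\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Fractal uncertainty near smooth submanifolds]{Fractal uncertainty near smooth submanifolds and an iterated broad-narrow estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact range of dimensions in which a smooth compact submanifold $S\subset\R^d$ obeys a fractal uncertainty principle. The principle holds against all $\al$-dimensional sets if and only if $\al<d-q$, where $q$ is the largest dimension of an affine subspace having contact of infinite order with $S$. The same threshold decides when the trace bound for Fourier averages of fractal measures over $S$ can be improved. There is no assumption on curvature or codimension. The proof combines multilinear restriction with Tverberg's theorem.
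\end{abstract}

\maketitle

\section{Introduction}

For $0<h<1$, the semiclassical Fourier transform on $\R^d$ is
$$
\mathcal F_hf(x)=h^{-d/2}\int e^{-2\pi i x\cdot\xi/h}f(\xi)\,d\xi .
$$
We say that sets $X,Y$, depending on $h$, obey a fractal uncertainty principle if
\begin{equation}\label{fup}
\|\one_X\mathcal F_h\one_Y\|_{L^2\to L^2}\le Ch^c\quad\text{for some }c>0.
\end{equation}

Bourgain and Dyatlov \cite{BD} proved \eqref{fup} for porous subsets of an interval. In higher dimensions it fails for neighborhoods of orthogonally complementary subspaces, and one asks which pairs are allowed; see \cite[Section 6]{Dy}. Han and Schlag \cite{HS} treated sets $Y$ covered by finitely many products of one-dimensional regular sets. Cohen \cite{Co} proved \eqref{fup} when $X$ is porous on balls and $Y$ is porous on lines. When the two dimensions add up to less than $d$, a volume bound already gives \eqref{fup}, and Backus, Leng and Tao \cite{BLT} improved that bound. These results leave out smooth curves and surfaces $Y$ paired with large sets $X$. Indeed, a tangent segment of length $r$ stays within $O(r^2)$ of a smooth manifold, so the manifold is not porous on lines.

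We give a complete criterion in this case. Let $S\subset\R^d$ be a compact embedded $C^\infty$ submanifold without boundary, of dimension $1\le n\le d-1$, and let $N_h(S)$ be its closed $h$-neighborhood. A linear subspace $V$ is \emph{flat} for $S$ at $\xi\in S$ if $\dist(\xi+v,S)=O(|v|^N)$ for every $N$, as $v\to0$ in $V$. Let $q(S)$ be the largest dimension of a subspace that is flat at some point of $S$. We consider measurable sets $X$ with
\begin{equation}\label{Xdim}
|X\cap B(x,r)|\le Ah^{d-\al}r^\al\qquad\text{for all }x\in\R^d,\ r\ge h .
\end{equation}
The $h$-neighborhood of an Ahlfors regular set of dimension $\al$ is an example.

\begin{theorem}\label{thm-FUP}
Let $0<\al<d$.

{\rm(a)} If $\al<d-q(S)$, there are $c,C>0$, depending only on $S$ and $\al$, such that
$$
\|\one_X\mathcal F_h\one_{N_h(S)}\|_{L^2\to L^2}\le CA^{1/2}h^c
$$
whenever $0<h<1$ and $X$ satisfies \eqref{Xdim}.

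{\rm(b)} If $\al\ge d-q(S)$, there are sets $X_h$ satisfying \eqref{Xdim}, with $A$ independent of $h$, for which this norm is at least $c_\e h^\e$ for every $\e>0$ and all small $h$.
\end{theorem}

A closely related problem goes back to Mattila \cite{Ma}. Let $\sigma$ be surface measure on $S$, and let $\beta(\al,S)$ be the supremum of those $\beta$ for which
$$
\int_S|\widehat\nu(R\xi)|^2\,d\sigma(\xi)\le C_\beta AR^{-\beta},\qquad R\ge1,
$$
holds for all probability measures $\nu$ on the unit ball with $\nu(B(x,r))\le Ar^\al$ for all $x,r$. The trace bound $\beta(\al,S)\ge\al-(d-n)$ holds for every $S$; see Sj\"olin \cite{Sj}. Strict inequality is known in the following model cases, truncated where necessary:
$$
\begin{cases}
\text{spheres and paraboloids},&\al<d\qquad\ \ \text{(\cite{Wo,LR,DZ})},\\
\text{nondegenerate curves},&\al<d\qquad\ \ \text{(\cite{CHL})},\\
\text{the light cone},&\al<d-1\quad\text{(\cite{Er,Ha})},\\
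\text{hyperbolic paraboloids},&\al<d-\kappa\quad\text{(\cite{BEH})}.
\end{cases}
$$
Here $\kappa$ is the smaller of the numbers of positive and negative principal curvatures. Cao, Li, Miao and Pang \cite{CLMP} obtained bounds, with sharp ranges for the elementary estimates, for quadratic manifolds of any codimension. Sharp rates for the paraboloid in $\R^3$ and for space curves appear in the recent preprints \cite{P1,P2}. To our knowledge, the range of strict inequality was not known for a general submanifold. It is as follows.

\begin{theorem}\label{thm-decay}
Let $0<\al<d$. Then
$$
\beta(\al,S)>\al-(d-n)\quad\text{if and only if}\quad\al<d-q(S).
$$
For $\al\ge d-q(S)$ we have $\beta(\al,S)=\al-(d-n)$.
\end{theorem}

\begin{remark}\label{rem}
If $S$ is real analytic, then $q(S)=0$. A flat line would contain a segment of $S$, and by analytic continuation the whole line would lie in the compact set $S$. So both improvements hold for every $\al<d$, however the curvature of $S$ vanishes or changes sign.

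The improvements are also local. They hold for a compact piece of a submanifold, with $q$ computed at the points of that piece. This recovers the four ranges above. Our gain in the exponent is much smaller than the known gains in those cases, and we do not determine its best value.
\end{remark}

Our estimates are uniform enough to allow variable coefficients. For the Laplacian, restrictions of eigenfunctions to fractal sets were studied in \cite{EP,GMX}. The next theorem improves the Sobolev bound $\la^{d-\al}$ for every scalar elliptic operator.

\begin{theorem}\label{thm-eig}
Let $P$ be an elliptic differential operator of order $\ell\ge1$ with smooth coefficients on a closed Riemannian manifold of dimension $d$, and let $0<\al<d$. There is $c=c(d,\ell,\al)>0$ such that
$$
\int|\varphi|^2\,d\nu\le C_{P,\al}\,\la^{d-\al-c}\|\varphi\|_2^2
$$
whenever $P\varphi=z\varphi$, $|z|=\la^\ell\ge1$, and $\nu(B(x,r))\le r^\al$ for all $x,r$.
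\end{theorem}

These three theorems follow from a weighted $L^2$ estimate for functions whose frequencies nearly solve a system of smooth equations.

\begin{definition}
A Borel measure $\mu$ on $\R^d$ is $\al$-dimensional if $\mu(B(x,r))\le r^\al$ for all $x$ and all $r\ge1$. For compact $\Om\subset\R^d$, let $\Ga(\Om)$ be the least constant such that
$$
\int|u|^2\,d\mu\le\Ga(\Om)\|u\|_2^2
$$
for all $\al$-dimensional $\mu$ and all continuous $u\in L^2$ with $\widehat u$ supported in $\Om$.
\end{definition}

For a smooth map $F:\R^d\to\R^m$, let $|F|$ be the largest absolute value of its components. For a subspace $V$ put
$$
J_kF(\xi,V)=\sup\big\{|\partial_{v_1}\cdots\partial_{v_j}F(\xi)|:\ 0\le j\le k,\ v_i\in V,\ |v_i|=1\big\},
$$
and let $\|F\|_{C^M}=\sup_\xi J_MF(\xi,\R^d)$. We call $V$ \emph{flat} for $F$ at $\xi$ if $J_kF(\xi,V)=0$ for every $k$. The zero set of $F$ may be singular.

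\begin{theorem}\label{thm-symbol}
Let $F:\R^d\to\R^m$ be smooth, let $\cK$ be compact, let $0\le\al<d$, and put $\Om_\de=\{\xi\in\cK:|F(\xi)|\le\de\}$.

{\rm(a)} If $\al<d-q$, with $q\geq 0$ an integer, and no subspace of dimension $q+1$ is flat at a point of $\cK$, then $\Ga(\Om_\de)\le C\de^c$ for some $c,C>0$ and all $0<\de\le1$.

{\rm(b)} If $\al\ge d-q$ and a subspace of dimension $q$ is flat at an interior point of $\cK$, then $\Ga(\Om_\de)\ge c_\e\de^\e$ for every $\e>0$ and all small $\de$.
\end{theorem}

By compactness, part (a) reduces to an inverse theorem with uniform constants:

\begin{theorem}\label{thm-inv}
Let $0\le q<d$ and $k\ge1$ be integers, and let $0\le\al<d-q$. There are $c\in(0,1)$ and $M$, depending only on $d,q,k,\al$, with the following property. Let $F:\R^d\to\R^m$ be smooth with $\|F\|_{C^M}\le1$, let $0<\de\le1$, and let $\Om$ be a compact set of diameter at most $L$ on which $|F|\le\de$. Then, with $C=C(d,q,k,\al,m,L)$, at least one of the following holds:
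\begin{itemize}
\item[(i)] $\Ga(\Om)\le C\de^c$;
\item[(ii)] $J_kF(\xi,V)\le C\de^c$ for some $\xi\in\Om$ and some $V$ of dimension $q+1$.
\end{itemize}
\end{theorem}

We use the broad-narrow decomposition of Bourgain and Guth \cite{BG} and the multilinear restriction theorem of Bennett, Carbery and Tao \cite{BCT}. As in \cite{Bo,LR,DGLZ,DZ}, H\"older's inequality converts an $L^p$ estimate into a bound against $\mu$. The narrow part is usually handled by decoupling and rescaling. For arbitrary surfaces in $\R^3$ a suitable decoupling is given in \cite{GMO}, where its direct analogue in higher dimensions is shown to fail. We use neither decoupling nor rescaling to smaller caps. Instead we record narrowness as a new equation $\partial_vF\approx0$ and repeat the decomposition for the enlarged system. After a bounded number of steps, Tverberg's theorem produces one direction along which $F$ vanishes to high order.

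Section \ref{sec-basic} collects elementary properties of $\Ga$. Section \ref{sec-flat} states the estimate that produces this direction and deduces Theorems \ref{thm-inv} and \ref{thm-symbol} from it. The estimate is proved in Section \ref{sec-BN}, and the applications in Section \ref{sec-app}.

\section{Concentration constants}\label{sec-basic}

We write $\widehat u(\xi)=\int e^{-2\pi ix\cdot\xi}u(x)\,dx$. In Theorem \ref{thm-inv} and the estimates leading to it, implicit constants may depend on $d,\al,m,L$ and on the orders of differentiation. They never depend on $\de,F,\Om,\mu$ or $u$. The exponent $C_d$ depends only on $d$ and may change from line to line.

Clearly $\Ga$ is monotone and invariant under translations and rotations, and $\Ga(\emptyset)=0$.

\begin{lemma}\label{lem-basic}
Let $0\le\al<d$. The following hold for compact sets.

{\rm(a)} $\Ga(\Om_1\cup\dots\cup\Om_N)\le\sum_i\Ga(\Om_i)$.

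{\rm(b)} If $\Om$ has diameter at most $r$, where $0<r\le L$, then $\Ga(\Om)\lesssim r^{d-\al}$.

{\rm(c)} If $d\ge2$ and $\Om\subset\Om'\times[s-1,s+1]$, then $\Ga(\Om)\lesssim\Ga(\Om')$. Here $\Ga(\Om')$ is taken in $\R^{d-1}$, with the same $\al$.
\end{lemma}

\begin{proof}
For (a), write $u=\sum u_i$, where the $\widehat u_i$ live on disjoint subsets of the $\Om_i$. Then
$$
\|u\|_{L^2(\mu)}\le\sum\Ga(\Om_i)^{1/2}\|u_i\|_2\le\Big(\sum\Ga(\Om_i)\Big)^{1/2}\|u\|_2 .
$$

For (b), translate $\Om$ into $B(0,r)$. Let $\phi$ be Schwartz with $\widehat\phi=1$ on the unit ball, and put $\phi_r=r^d\phi(r\,\cdot)$. Then $u=u*\phi_r$, so $|u|^2\lesssim|u|^2*|\phi_r|$. Also $\int|\phi_r(x-y)|\,d\mu(x)\lesssim r^{d-\al}$ for every $y$.

For (c), the same reproducing formula in the last variable gives
$$
|u(x',x_d)|^2\lesssim\int|u(x',y)|^2(1+|x_d-y|)^{-2}\,dy .
$$
Let $\mu_y$ be the projection of $(1+|x_d-y|)^{-2}d\mu(x)$ to $\R^{d-1}$. Summing over unit intervals in $x_d$ shows that $\mu_y(B(x',r))\lesssim r^\al$ for $r\ge1$. Since $u(\cdot,y)$ has Fourier support in $\Om'$,
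$$
\int|u|^2d\mu\lesssim\iint|u(x',y)|^2\,d\mu_y(x')\,dy\lesssim\Ga(\Om')\|u\|_2^2. \qedhere
$$
\end{proof}

By (b), upper bounds of the form $\Ga(\Om)\lesssim\de^c$ are trivial when $\de$ is bounded below. We therefore take $\de$ small whenever it is convenient.

\section{Flat directions and proof of Theorem \ref{thm-inv}}\label{sec-flat}

The following estimate is proved in Section \ref{sec-BN}.

\begin{theorem}[Reduction to a flat direction]\label{thm-dir}
Let $0\le\al<d$ and let $K\ge1$ be an integer. There is $b=b(d,\al,K)\in(0,1)$ with the following property. Let $F:\R^d\to\R^m$ be smooth with $\|F\|_{C^{d^2K+1}}\le1$, let $0<\de\le1$, and let $\Om$ be a compact set of diameter at most $L$ on which $|F|\le\de$. Then there are a unit vector $w$ and a compact, possibly empty, set $\Om^*\subset N_{C\de^b}(\Om)$ such that
$$
|\partial_w^jF|\le C\de^b\ \text{ on }\Om^*\quad(0\le j\le K),
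\qquad
\Ga(\Om)\le C\big(\de^b+\Ga(\Om^*)\big).
$$
Here $C=C(d,\al,K,m,L)$.
\end{theorem}

The set $\Om^*$ cannot be omitted. For a cone or a hyperbolic paraboloid and $\al\ge d-1$, the neighborhood of a single segment in the surface already has $\Ga\sim1$. What matters is that one direction $w$ serves for all of $\Om^*$. We can therefore remove that direction by Lemma \ref{lem-basic}(c).

\begin{proof}[Proof of Theorem \ref{thm-inv}]
We induct on $q$, for all $d$, $m$ and $L$ at once. Note that $J_kF(\xi,V)$ is $1$-Lipschitz in $\xi$ when $\|F\|_{C^{k+1}}\le1$.

Let $q=0$, and apply Theorem \ref{thm-dir} with $K=k$. If $\Om^*$ is empty, (i) holds with $c=b$. Otherwise (ii) holds with $V=\R w$ at a point of $\Om$ within $C\de^b$ of $\Om^*$.

Let $q\ge1$. Since $\al<(d-1)-(q-1)$, the theorem holds for $(d-1,q-1,k,\al)$ with some constants $c',M'$. Put
$$
K=k+\lceil2/c'\rceil,\qquad M=\max(d^2K+1,\,M'+k).
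$$
Apply Theorem \ref{thm-dir}, and rotate so that $w=e_d$. Let $\tau=C\de^b$ be the bound given there; we may assume $\tau\le1/4$. Put $\eta=\tau^{c'/2}$, so that $\eta^{K-k}\le\tau$.

Cover $\Om^*$ by $O(\eta^{-1})$ slabs $\{|\xi_d-s|\le\eta\}$. Let $\Om_s'\subset\R^{d-1}$ be the projection of the part of $\Om^*$ in such a slab, and define
$$
G_s(\xi')=\big(\partial_d^jF(\xi',s)\big)_{0\le j\le k}.
$$
Then $\|G_s\|_{C^{M'}}\le1$. If $(\xi',\xi_d)\in\Om^*$ lies in the slab and $j\le k$, Taylor's formula about $\xi_d$ gives
$$
|\partial_d^jF(\xi',s)|\le\tau\sum_{l<K-j}\frac{\eta^l}{l!}+\eta^{K-j}\le4\tau .
$$
So the induction hypothesis applies to $G_s$ and $\Om_s'$, with $4\tau$ in place of $\de$.

Suppose that (i) holds for every $s$. By Lemma \ref{lem-basic}(a) and (c),
$$
\Ga(\Om^*)\lesssim\eta^{-1}\tau^{c'}=\tau^{c'/2}.
$$
Hence (i) holds for $\Om$ with $c=bc'/2$.

Otherwise $J_kG_s(\xi',V')\lesssim\tau^{c'}$ for some $s$, some $\xi'\in\Om_s'$ and some $V'\subset\R^{d-1}$ of dimension $q$. Let $V=V'\oplus\R e_d$. On the hyperplane $\xi_d=s$, a derivative of $F$ of order at most $k$ along $V$ is a bounded linear combination of derivatives of components of $G_s$ along $V'$. Thus $J_kF((\xi',s),V)\lesssim\tau^{c'}$. The point $(\xi',s)$ is within $\eta+\tau$ of $\Om$, so (ii) holds with the same $c$.
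\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-symbol}]
(a) The functions $J_kF(\xi,V)$ are continuous on the product of $\cK$ with the Grassmannian of $(q+1)$-planes, and they increase with $k$. By hypothesis the open sets $\{J_kF>0\}$ cover this compact space. So for some $k\ge1$ the function $J_kF$ has a positive lower bound there. Take $M$ from Theorem \ref{thm-inv}. Multiply $F$ by a cutoff equal to $1$ near $\cK$, and then by a small constant, so that $\|F\|_{C^M}\le1$. Alternative (ii) is impossible for small $\de$, and (i) is the claim.

(b) We use the usual example of orthogonal subspaces; compare \cite{Dy,BEH}. Let $V$ be flat at the interior point $\xi_0$, and write $x=(x',x'')\in V\times V^\perp$. Put $r=\de^\e$. For a small constant $c_0$ and small $\de$, the set $\Om_\de$ contains
$$
\xi_0+B_V(0,r)\times B_{V^\perp}(0,c_0\de).
$$
Let $f,g$ be nonzero Schwartz functions with Fourier support in the unit balls of $V$ and $V^\perp$, with $f(0)\ne0$. Put
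$$
u(x)=e^{2\pi i\xi_0\cdot x}f(rx')\,g(c_0\de x'').
$$
Since $d-q\le\al$, a constant multiple of Lebesgue measure on $\{|x'|\le1\}$ is $\al$-dimensional. Moreover
\begin{equation}\label{example}
\int_{|x'|\le1}|u|^2\,dx\gtrsim r^q\|u\|_2^2=\de^{q\e}\|u\|_2^2 .
\end{equation}
As $\e$ is arbitrary, this proves (b).
\end{proof}

\section{Iterated broad-narrow estimate}\label{sec-BN}

Theorem \ref{thm-dir} comes from repeating the following single step.

\begin{proposition}\label{prop-step}
Let $0\le\al<d$. There is $a=a(d,\al)\in(0,1)$ with the following property. Let $F:\R^d\to\R^m$ be smooth with $\|F\|_{C^2}\le1$, let $0<\de\le1$, and let $\Om$ be a compact set of diameter at most $L$ on which $|F|\le\de$. Then there are a unit vector $v$ and a compact, possibly empty, set $\Om'\subset N_{\de^a}(\Om)$ such that
$$
|F|,\ |\partial_vF|\le\de^a\ \text{ on }\Om',\qquad
\Ga(\Om)\lesssim\de^a+\Ga(\Om').
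$$
\end{proposition}

\subsection{Multilinear restriction at a small angle}

Let $d\ge2$ and $p=2d/(d-1)$. We use the multilinear restriction theorem in its form for neighborhoods of hypersurfaces.

\begin{theorem}[Bennett--Carbery--Tao {\cite[Theorem 1.16 and Lemma 2.2]{BCT}}]\label{thm-BCT}
For $1\le i\le d$, let $\Sigma_i$ be the graph of a smooth function on a fixed ball in $e_i^\perp$, with $C^2$ norm at most $A$. Suppose that the unit normals of $\Sigma_i$ are within $1/(10d)$ of $\pm e_i$. If $R\ge1$ and $\widehat f_i$ is supported in $N_{1/R}(\Sigma_i)$, then on every ball $B_R$ of radius $R$,
$$
\Big\|\prod_{i=1}^d|f_i|^{1/d}\Big\|_{L^p(B_R)}\le C_{A,\e}R^{-1/2+\e}\prod_{i=1}^d\|f_i\|_2^{1/d}
$$
for every $\e>0$.
\end{theorem}

We need polynomial dependence on the transversality. A linear change of variables provides it.

\begin{lemma}\label{lem-angle}
Let $\gamma>0$ be small in terms of $d$, and let $0<\de\le\gamma^3$. Let $G_1,\dots,G_d$ be smooth real functions with $\|G_i\|_{C^2}\le1$, and let $\xi_1,\dots,\xi_d$ be points with
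$$
|G_i(\xi_i)|\le\de,\qquad|\det(\nabla G_1(\xi_1),\dots,\nabla G_d(\xi_d))|\ge\gamma .
$$
If $\widehat f_i$ is supported in $\{|\xi-\xi_i|\le2\gamma^3,\ |G_i(\xi)|\le2\de\}$, then on every cube $B$ of side at most $2/\de$,
$$
\Big\|\prod_{i=1}^d|f_i|^{1/d}\Big\|_{L^p(B)}\lesssim_\e\gamma^{-C_d}\de^{1/2-\e}\prod_{i=1}^d\|f_i\|_2^{1/d}.
$$
\end{lemma}

\begin{proof}
Let $T$ be the matrix with rows $\nabla G_i(\xi_i)$. Then $\|T\|\lesssim1$ and $\|T^{-1}\|\lesssim\gamma^{-1}$. Define
$$
\widetilde G_i(\zeta)=\gamma^{-2}\big(G_i(\xi_i+\gamma^2T^{-1}\zeta)-G_i(\xi_i)\big),
$$
and let $\widetilde f_i$ have Fourier transform $\widehat f_i(\xi_i+\gamma^2T^{-1}\zeta)$. We have $\widetilde G_i(0)=0$ and $\nabla\widetilde G_i(0)=e_i$, and the second derivatives of $\widetilde G_i$ are $O(1)$. So in a ball about $0$ whose radius depends only on $d$, the zero set of $\widetilde G_i$ is a graph $\Sigma_i$ as in Theorem \ref{thm-BCT}, with $A\lesssim1$.

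On the Fourier support of $\widetilde f_i$ we have $|\zeta|\lesssim\gamma$ and $|\widetilde G_i|\le3\de\gamma^{-2}$. This support therefore lies in $N_{1/R}(\Sigma_i)$, where $R=\gamma^2/(6\de)\ge1$. Also
$$
|f_i(x)|=|\det(\gamma^2T^{-1})|\,\big|\widetilde f_i\big(\gamma^2(T^{-1})^tx\big)\big| .
$$
The image of $B$ under $\gamma^2(T^{-1})^t$ has diameter $O(\gamma/\de)$, so it is covered by $O(\gamma^{-d})$ balls of radius $R$. Apply Theorem \ref{thm-BCT} on each ball. All Jacobians lie between $\gamma^{C_d}$ and $\gamma^{-C_d}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-step}}

We take $a$ to be a small multiple of $d-\al$, the multiple depending only on $d$. If $\de$ is bounded below we may take $\Om'=\emptyset$, so let $\de$ be small. Put
$$
\eta=\tfrac12\de^a,\qquad\gamma=\eta^d,\qquad\rho=\gamma^3 .
$$
Then $\de\le\rho$ and $2\rho\le\eta$. For a unit vector $v$ let
$$
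\Om_v=\{\xi\in N_\rho(\Om):|\partial_vF(\xi)|\le2\eta\}.
$$
On this compact set $|F|\le\de+\rho\le2\eta$. We will show that
\begin{equation}\label{goal}
\Ga(\Om)\lesssim\eta+\sup_{|v|=1}\Ga(\Om_v).
\end{equation}
The supremum is finite by Lemma \ref{lem-basic}(b). The proposition then follows by taking for $\Om'$ a set $\Om_v$ that attains at least half of it.

Suppose first that $d=1$. Cover $\Om$ by $O(\eta^{-1})$ intervals of length $\eta$. If one of them contains a point where $|F'|>2\eta$, then some component $G$ of $F$ has $|G'|\ge\eta$ throughout that interval. The part of $\Om$ in the interval then has diameter at most $2\de/\eta$. The rest of $\Om$ lies in $\Om_v$, with $v=1$. Lemma \ref{lem-basic} gives
$$
\Ga(\Om)\lesssim\Ga(\Om_v)+\eta^{-1}(\de/\eta)^{1-\al},
$$
which implies \eqref{goal} when $a\le(1-\al)/3$.

Now let $d\ge2$. After a translation, $\Om\subset B(0,L)$. Fix an $\al$-dimensional $\mu$ and a nonzero $u$ with Fourier support in $\Om$. A grid of half-open cubes of diameter $\rho$ cuts $\Om$ into $O(\rho^{-d})$ nonempty pieces $\theta$. Choose $\xi_\theta\in\theta$ and define $\widehat u_\theta=\one_\theta\widehat u$.

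Let $\psi$ be Schwartz, with $\widehat\psi$ supported in the unit ball and $|\psi|\ge1$ on $B(0,3d)$. For a cube $Q$ with center $x_Q$ and side $l_Q$, put
$$
\psi_Q(x)=\psi\Big(\frac{x-x_Q}{l_Q}\Big),\qquad E_Q=\sum_\theta\|\psi_Qu_\theta\|_2^2 .
$$
For any tiling of $\R^d$ by translates of a cube,
\begin{equation}\label{sumE}
\sum_QE_Q\lesssim\|u\|_2^2 .
\end{equation}

From now on $Q$ runs over a grid of cubes of side $1/\rho$. The Fourier support of $\psi_Qu_\theta$ lies in $N_\rho(\Om)\cap B(\xi_\theta,2\rho)$, and these sets have bounded overlap. So for every family $\Theta$ of pieces,
\begin{equation}\label{orth}
\Big\|\psi_Q\sum_{\theta\in\Theta}u_\theta\Big\|_2^2\lesssim E_Q .
\end{equation}
All frequencies are $O(1)$, so Bernstein's inequality gives
\begin{equation}\label{bern}
\sup_Q|u|^2\lesssim E_Q,\qquad\|\nabla(\psi_Qu_\theta)\|_\infty\lesssim E_Q^{1/2}.
\end{equation}

Call $\theta$ \emph{significant} for $Q$ if $\sup_Q|u_\theta|>\rho^{2d}E_Q^{1/2}$. Call a tuple $(\theta_1,\dots,\theta_d)$ \emph{transverse} if there are components $G_1,\dots,G_d$ of $F$ with
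$$
|\det(\nabla G_1(\xi_{\theta_1}),\dots,\nabla G_d(\xi_{\theta_d}))|\ge\gamma .
$$
Repetitions are allowed among the pieces and among the components. The cube $Q$ is \emph{broad} if some transverse tuple consists of pieces significant for $Q$. Otherwise it is \emph{narrow}.

\medskip
\noindent\emph{Narrow cubes.} Let $Q$ be narrow. Consider the vectors $\nabla G(\xi_\theta)$, where $G$ is a component of $F$ and $\theta$ is significant. Select them one at a time, each at distance more than $\eta$ from the span of those already selected. If we could select $d$ of them, their determinant would exceed $\eta^d=\gamma$ in absolute value. Hence all these vectors lie within $\eta$ of a proper subspace. A unit vector $v$ orthogonal to that subspace satisfies $|\partial_vF(\xi_\theta)|\le\eta$ for every significant $\theta$.

It follows that $\psi_Q\sum_{\theta\text{ significant}}u_\theta$ has Fourier support in $\Om_v$. The other pieces contribute $O(\rho^dE_Q^{1/2})$ to $|u|$ on $Q$, and $\mu(Q)\lesssim\rho^{-d}$. By \eqref{orth},
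$$
\int_Q|u|^2\,d\mu\lesssim\big(\Ga(\Om_v)+\rho^d\big)E_Q .
$$
The vector $v$ depends on $Q$, but this does not matter. Summing with \eqref{sumE}, we get
\begin{equation}\label{narrow}
\sum_{Q\text{ narrow}}\int_Q|u|^2\,d\mu\lesssim\Big(\eta+\sup_v\Ga(\Om_v)\Big)\|u\|_2^2 .
\end{equation}

\medskip
\noindent\emph{Broad cubes.} Let $\theta$ be significant for $Q$. By \eqref{bern} and the boundedness of $\psi$, we have $|u_\theta|\gtrsim\rho^{2d}E_Q^{1/2}$ on a ball of radius $\sim\rho^{2d}$ centered in $Q$. With $H=2\sqrt d/\rho$, this gives
$$
\int_{|y|\le H}|u_\theta(x+y)|^{p/d}\,dy\gtrsim\rho^{C_d}E_Q^{p/(2d)}\qquad\text{for all }x\in Q .
$$
Multiply $d$ of these inequalities and integrate over $Q$. For every broad $Q$ we obtain
\begin{equation}\label{broadQ}
E_Q^{p/2}\lesssim\rho^{-C_d}\sum_{(\theta_i)\text{ transverse}}\ \int_{|y_1|,\dots,|y_d|\le H}\int_Q\prod_{i=1}^d|u_{\theta_i}(x+y_i)|^{p/d}\,dx\,dy .
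\end{equation}

Group the cubes $Q$ into a grid of larger cubes $B$, of side between $1/\de$ and $2/\de$. For $x\in B$ and $|y_i|\le H$ we have $|\psi_B(x+y_i)|\ge1$. The function $f_i=(\psi_Bu_{\theta_i})(\cdot+y_i)$ has Fourier support in $N_\de(\theta_i)$, where $|\xi-\xi_{\theta_i}|\le2\gamma^3$ and $|F|\le2\de$. Also $\|f_i\|_2^2\le E_B$. So Lemma \ref{lem-angle} applies to each transverse tuple and each $(y_1,\dots,y_d)$. The number of tuples and the volume of the $y$-region are both $O(\rho^{-d^2})$. Summing \eqref{broadQ} over the broad $Q\subset B$ yields
\begin{equation}\label{broadB}
\Big(\sum_{Q\subset B\text{ broad}}E_Q^{p/2}\Big)^{2/p}\lesssim_\e\rho^{-C_d}\de^{1-2\e}E_B .
\end{equation}

Since $\mu(Q)\lesssim\rho^{-d}$ and $\mu(B)\lesssim\de^{-\al}$,
$$
\Big(\sum_{Q\subset B}\mu(Q)^d\Big)^{1/d}\lesssim\rho^{-d}\de^{-\al/d}.
$$
We have $1/d+2/p=1$. Thus \eqref{bern}, H\"older's inequality and \eqref{broadB} give
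$$
\sum_{Q\subset B\text{ broad}}\int_Q|u|^2\,d\mu\lesssim\sum_{Q\subset B\text{ broad}}\mu(Q)E_Q\lesssim_\e\rho^{-C_d}\de^{(d-\al)/d-2\e}E_B .
$$
Take $\e=(d-\al)/(4d)$, and recall that $\rho=(\de^a/2)^{3d}$. If $a/(d-\al)$ is small enough in terms of $d$, the right side is $O(\eta E_B)$. Sum over $B$ using \eqref{sumE} and add \eqref{narrow}. This proves \eqref{goal}. \qed

\subsection{Proof of Theorem \ref{thm-dir}}

We need one result from convex geometry.

\begin{theorem}[Tverberg \cite{Tv}]\label{thm-Tv}
Any list of at least $(K-1)(D+1)+1$ points in $\R^D$ can be partitioned into $K$ sublists whose convex hulls have a common point.
\end{theorem}

Let $I=d^2K$, and start with $F_0=F$, $\Om_0=\Om$ and $\de_0=\de$. For $i=1,\dots,I$, apply Proposition \ref{prop-step} to $F_{i-1},\Om_{i-1},\de_{i-1}$. Call the resulting vector and set $v_i$ and $\Om_i$, and put
$$
F_i=(F_{i-1},\partial_{v_i}F_{i-1}),\qquad\de_i=\de_{i-1}^a .
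$$
Then $|F_i|\le\de_i$ on $\Om_i$ and $\|F_i\|_{C^{I+1-i}}\le1$, so each application is legitimate. The numbers of components are at most $2^Im$, and the diameters are at most $L+2I$.

Let $b=a^I$ and $\Om^*=\Om_I$. Then $\Om^*\subset N_{I\de^b}(\Om)$ and $\Ga(\Om)\lesssim\de^b+\Ga(\Om^*)$. The components of $F_I$ are the derivatives of the components of $F$ along all sublists of $v_1,\dots,v_I$. Hence
\begin{equation}\label{mixed}
|\partial_{v_{i_1}}\cdots\partial_{v_{i_j}}F|\le\de^b\ \text{ on }\Om^*\quad\text{whenever }i_1,\dots,i_j\text{ are distinct}.
\end{equation}

It remains to pass from these mixed derivatives to powers of a single derivative. Each $v_i$ has a coordinate of absolute value at least $d^{-1/2}$. For at least $dK$ indices this is the same coordinate, say the first. For those indices, let $\widetilde v_i$ be $v_i$ divided by its first coordinate. Then $|\widetilde v_i|\le\sqrt d$, and $\widetilde v_i$ lies in the affine hyperplane $\{x_1=1\}$.

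Apply Theorem \ref{thm-Tv} in this hyperplane, with $D=d-1$. We obtain disjoint sets of indices $\mathcal I_1,\dots,\mathcal I_K$ and a vector $\widetilde w$ such that
$$
\widetilde w=\sum_{i\in\mathcal I_l}t_i\widetilde v_i,\qquad t_i\ge0,\qquad\sum_{i\in\mathcal I_l}t_i=1\qquad(1\le l\le K).
$$
For $j\le K$, expand the $l$-th factor of $\partial_{\widetilde w}^j$ using the $l$-th representation:
$$
\partial_{\widetilde w}^jF=\sum_{i_1\in\mathcal I_1}\cdots\sum_{i_j\in\mathcal I_j}t_{i_1}\cdots t_{i_j}\,\partial_{\widetilde v_{i_1}}\cdots\partial_{\widetilde v_{i_j}}F .
$$
In each term the indices are distinct. So \eqref{mixed} gives $|\partial_{\widetilde w}^jF|\le d^{j/2}\de^b$ on $\Om^*$. The first coordinate of $\widetilde w$ is $1$, so $|\widetilde w|\ge1$, and $w=\widetilde w/|\widetilde w|$ is the required direction. \qed

\section{Submanifolds and eigenfunctions}\label{sec-app}

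Let $\pi$ be the nearest point projection onto $S$, which is smooth near $S$. Take a small $r_0>0$ and a smooth map $F$ that equals $\xi-\pi(\xi)$ on a neighborhood of $\cK=N_{r_0}(S)$. On $\cK$ we have $|F|\le\dist(\cdot,S)\le\sqrt d\,|F|$. By Taylor's formula, $F$ and $S$ have the same flat subspaces at the points of $\cK$. Theorem \ref{thm-symbol}(a) therefore gives
\begin{equation}\label{GaS}
\Ga(N_\de(S))\lesssim\de^c\qquad\text{if }\al<d-q(S).
\end{equation}
For a compact piece of a submanifold, the positive lower bound for $J_kF$ over the piece persists on a neighborhood of it. So \eqref{GaS} holds for the piece as well, which gives the local statement in Remark \ref{rem}.

\subsection{Proof of Theorem \ref{thm-FUP}}

Let $f$ be supported in $N_h(S)$, and define $u$ by $\widehat u=f$. Then
$$
\|\one_X\mathcal F_hf\|_2^2=\int_{-X/h}|u|^2\,dx .
$$
By \eqref{Xdim}, the measure $A^{-1}\one_{-X/h}\,dx$ is $\al$-dimensional, so (a) follows from \eqref{GaS}. For (b), let $V$ be a flat subspace of dimension $q(S)$, take $X_h=N_h(V^\perp)$, and use \eqref{example} with $\de=h/\sqrt d$. \qed

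\subsection{Proof of Theorem \ref{thm-decay}}

For $g\in L^2(\sigma)$ put
$$
u(y)=\psi(y/R)\int_Se^{2\pi iy\cdot\xi}g(\xi)\,d\sigma(\xi),
$$
with $\psi$ as in Section \ref{sec-BN}. Then $\widehat u$ is supported in $N_{1/R}(S)$. Since $\sigma(B(\xi,1/R))\lesssim R^{-n}$, Cauchy--Schwarz gives $\|u\|_2^2\lesssim R^{d-n}\|g\|_{L^2(\sigma)}^2$. The image of $A^{-1}R^\al\nu$ under $x\mapsto-Rx$ is $\al$-dimensional. Therefore
$$
\Big|\int_S\widehat\nu(R\xi)g(\xi)\,d\sigma\Big|^2\le\int|u(-Rx)|^2\,d\nu(x)\lesssim AR^{d-n-\al}\,\Ga(N_{1/R}(S))\,\|g\|_{L^2(\sigma)}^2 .
$$
Lemma \ref{lem-basic}(b) and duality give $\beta(\al,S)\ge\al-(d-n)$. By \eqref{GaS}, the inequality is strict when $\al<d-q(S)$.

Now let $\al\ge d-q$, where $q=q(S)$, and let $V$ be a $q$-dimensional subspace that is flat at $\xi_0\in S$. Write $x=(x',x'')\in V\times V^\perp$. Fix a smooth $\phi\ge0$, supported in the unit ball, with $\widehat\phi\ge0$ and $\widehat\phi(0)=1$. For $0<\e<1$ put $t=R^{-1+\e}$ and
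$$
d\nu=Z^{-1}\big(1+\cos(2\pi R\xi_0\cdot x)\big)\,t^{-q}\phi(x'/t,x'')\,dx .
$$
Here $Z\in[1,2]$ makes $\nu$ a probability measure. We have
$$
\nu(B(x,r))\lesssim t^{-q}\min(r,t)^qr^{d-q}\le t^{d-q-\al}r^\al .
$$
Since $\widehat\phi\ge0$, for a small constant $c_0$ we have $\widehat\nu(R\xi)\gtrsim1$ on the box
$$
\xi_0+B_V(0,c_0R^{-\e})\times B_{V^\perp}(0,c_0/R).
$$
For large $R$, the disc $\xi_0+B_V(0,c_0R^{-\e}/2)$ lies within $c_0/(100R)$ of $S$. So the box contains $\gtrsim R^{q(1-\e)}$ disjoint balls of radius $c_0/(4R)$ centered on $S$, and its $\sigma$-measure is $\gtrsim R^{q(1-\e)-n}$. Any admissible $\beta$ must then satisfy
$$
R^{q(1-\e)-n}\lesssim R^{(1-\e)(\al+q-d)-\beta}.
$$
This says that $\beta\le n-(1-\e)(d-\al)$. Let $\e\to0$. \qed

\subsection{Proof of Theorem \ref{thm-eig}}

Elliptic regularity gives $\|\varphi\|_{H^s}\lesssim_s\la^s\|\varphi\|_2$ for $s\ge0$. By Sobolev embedding we may assume that $\la$ is large. Cover the manifold by boundedly overlapping balls $B_i$ of radius $\la^{-1/2}$ and center $x_i$, each inside a chart of a fixed finite atlas. Take a subordinate partition of unity $\chi_i$ whose derivatives of order $j$ are $O(\la^{j/2})$. In coordinates, put
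$$
u_i(y)=(\chi_i\varphi)(x_i+y/\la),\qquad
W_i=\la^d\sum_{j\le\ell+d}\la^{-2j}\|\nabla^j\varphi\|_{L^2(B_i)}^2 .
$$
Then $\sum_iW_i\lesssim\la^d\|\varphi\|_2^2$ and $\|u_i\|_2^2\lesssim W_i$.

Let $p_i(D)$, with $D=\partial/(2\pi i)$, be the principal part of $P$ frozen at $x_i$, and let $\omega=z/|z|$. We have
$$
(p_i(D)-z)(\chi_i\varphi)=(p_i(D)-P)(\chi_i\varphi)+[P,\chi_i]\varphi .
$$
The top order coefficients of $p_i(D)-P$ are $O(\la^{-1/2})$ on $B_i$. After rescaling, every derivative that falls on $\chi_i$ or on a coefficient also gains at least $\la^{-1/2}$. Hence
$$
\|(p_i(D)-\omega)u_i\|_{H^d}^2\lesssim\la^{-1}W_i .
$$

Let $\de=\la^{-1/4}$ and $\Om=\{\xi:|p_i(\xi)-\omega|\le\de\}$. By ellipticity, $\Om$ lies in a fixed ball. Write $u_i=u'+u''$ with $\widehat{u'}=\one_\Om\widehat u_i$, and let $\mu$ be $\al$-dimensional. Sobolev embedding on unit cubes gives
$$
\int|u''|^2\,d\mu\lesssim\|u''\|_{H^d}^2\lesssim\de^{-2}\la^{-1}W_i=\la^{-1/2}W_i .
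$$
For $u'$ we use Theorem \ref{thm-inv} with $q=0$ and $k=\ell$. We take for $F$ the real and imaginary parts of $p_i-\omega$, cut off outside a larger fixed ball and multiplied by a small constant. For unit vectors $v$, the quantity $|\partial_v^\ell p_i|=\ell!\,|p_i(v)|$ is bounded below uniformly in $i$ and $v$. So alternative (ii) is impossible for large $\la$. Thus
$$
\int|u_i|^2\,d\mu\lesssim\la^{-c}W_i,\qquad c=c(d,\ell,\al)>0.
$$

Finally, the image of $\la^\al\nu|_{B_i}$ under $x\mapsto\la(x-x_i)$ is a bounded multiple of an $\al$-dimensional measure. Therefore
$$
\int|\varphi|^2\,d\nu\lesssim\sum_i\int|\chi_i\varphi|^2\,d\nu\lesssim\la^{-\al-c}\sum_iW_i\lesssim\la^{d-\al-c}\|\varphi\|_2^2 .
$$
This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{BLT} A. Backus, J. Leng and Z. Tao, \emph{The fractal uncertainty principle via Dolgopyat's method in higher dimensions}, arXiv:2302.11708.

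\bibitem{BEH} A. Barron, M. B. Erdo\u{g}an and T. L. J. Harris, \emph{Fourier decay of fractal measures on hyperboloids}, Trans. Amer. Math. Soc. \textbf{374} (2021), 1041--1075.

\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. \textbf{196} (2006), 261--302.

\bibitem{Bo} J. Bourgain, \emph{On the Schr\"odinger maximal function in higher dimension}, Proc. Steklov Inst. Math. \textbf{280} (2013), 46--60.

\bibitem{BD} J. Bourgain and S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. (2) \textbf{187} (2018), 825--867.

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

\bibitem{CLMP} Z. Cao, J. Li, C. Miao and Y. Pang, \emph{Weighted $L^2$ restriction and comparison of nondegeneracy conditions for quadratic manifolds of arbitrary codimensions}, arXiv:2506.18657.

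\bibitem{CHL} Y. Choi, S. Ham and S. Lee, \emph{Average decay estimates for Fourier transforms of measures supported on curves}, J. Fourier Anal. Appl. \textbf{23} (2017), 1028--1061.

\bibitem{Co} A. Cohen, \emph{Fractal uncertainty in higher dimensions}, arXiv:2305.05022.

\bibitem{DGLZ} X. Du, L. Guth, X. Li and R. Zhang, \emph{Pointwise convergence of Schr\"odinger solutions and multilinear refined Strichartz estimates}, Forum Math. Sigma \textbf{6} (2018), e14.

\bibitem{DZ} X. Du and R. Zhang, \emph{Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions}, Ann. of Math. (2) \textbf{189} (2019), 837--861.

\bibitem{Dy} S. Dyatlov, \emph{An introduction to fractal uncertainty principle}, J. Math. Phys. \textbf{60} (2019), 081505.

\bibitem{Er} M. B. Erdo\u{g}an, \emph{A note on the Fourier transform of fractal measures}, Math. Res. Lett. \textbf{11} (2004), 299--313.

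\bibitem{EP} S. Eswarathasan and M. Pramanik, \emph{Restriction of Laplace--Beltrami eigenfunctions to arbitrary sets on manifolds}, Int. Math. Res. Not. (2022), no. 2, 1538--1600.

\bibitem{GMX} C. Gao, C. Miao and Y. Xi, \emph{Refined $L^p$ restriction estimate for eigenfunctions on Riemannian surfaces}, arXiv:2411.01577.

\bibitem{GMO} L. Guth, D. Maldague and C. Oh, \emph{$\ell^2$ decoupling theorem for surfaces in $\R^3$}, arXiv:2403.18431.

\bibitem{HS} R. Han and W. Schlag, \emph{A higher-dimensional Bourgain--Dyatlov fractal uncertainty principle}, Anal. PDE \textbf{13} (2020), 813--863.

\bibitem{Ha} T. L. J. Harris, \emph{Improved decay of conical averages of the Fourier transform}, Proc. Amer. Math. Soc. \textbf{147} (2019), 4781--4796.

\bibitem{LR} R. Luc\`a and K. M. Rogers, \emph{Average decay of the Fourier transform of measures with applications}, J. Eur. Math. Soc. \textbf{21} (2019), 465--506.

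\bibitem{Ma} P. Mattila, \emph{Spherical averages of Fourier transforms of measures with finite energy; dimensions of intersections and distance sets}, Mathematika \textbf{34} (1987), 207--228.

\bibitem{Sj} P. Sj\"olin, \emph{Estimates of averages of Fourier transforms of measures with finite energy}, Ann. Acad. Sci. Fenn. Math. \textbf{22} (1997), 227--236.

\bibitem{Tv} H. Tverberg, \emph{A generalization of Radon's theorem}, J. London Math. Soc. \textbf{41} (1966), 123--128.

\bibitem{Wo} T. Wolff, \emph{Decay of circular means of Fourier transforms of measures}, Int. Math. Res. Not. (1999), no. 10, 547--567.

\bibitem{P1} \emph{Sharp Fourier decay of fractal measures on the paraboloid in $\R^3$}, preprint, arXiv:2612.20943.

\bibitem{P2} \emph{Sharp Fourier decay of fractal measures on space curves in $\R^d$}, preprint, arXiv:2612.46961.

\end{thebibliography}
\end{document}
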